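\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ov}{\overline}

\begin{document}

\title{The norm of a factor of an integer polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11C08, 30C10; Secondary 11R06, 31A15, 68W30}
\keywords{Integer polynomials, factors, uniform norm, Mahler measure,
logarithmic energy, cyclotomic polynomials}

\begin{abstract}
Let $p$ be an integer polynomial of degree $n$, with sup norm at most $e^h$ on
the unit circle. We find how large its factors in $\Z[z]$ can be. If $h\le n$,
then every factor satisfies $\log\|q\|\le h+5\sqrt{nh}\,\log(1+n/h)$, and the
power of the logarithm cannot be lowered below $\sqrt2-1/2$. If $h\ge n/5$, then
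the largest value of $\log\|q\|$ is $h+n\log\frac{1+\sqrt{17}}{4}+O(\log n)$.
This gives the best constant in the Mignotte--Granville--Boyd inequality over the
integers. We also treat several variables, and obtain essentially optimal bit
complexity bounds for exact division and for greatest common divisors with
cofactors in $\Z[z]$.
\end{abstract}

\maketitle

\section{Introduction}

Let $p(z)$ be a nonzero polynomial with integer coefficients. By a {\it factor}
of $p$ we mean a polynomial $q$ such that
$$ p(z)=q(z)\,r(z),\qquad q,r\in\Z[z]. $$
Write $\|f\|_E$ for the sup norm on a compact set $E$, and $\|f\|$ for the sup
norm on the unit circle $\T$. The largest coefficient of $f$ lies between
$\|f\|/(1+\deg f)$ and $\|f\|$ in modulus. Our problem is to find
\begin{equation}\label{1.1}
B(n,h):=\max\{\log\|q\|:\ q \text{ is a factor of } p,\ \deg p\le n,\
\log\|p\|\le h\}.
\end{equation}
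This quantity sets the working precision of the standard algorithms for
factoring, for exact division and for greatest common divisors (see \cite{Ab}
and \cite{GG}).

Inequalities of the form
\begin{equation}\label{1.2}
\|q\|\le C^n\,\|p\|
\end{equation}
were proved with successively smaller constants by Mignotte \cite{Mi1}, Granville
\cite{Gr}, Glesser \cite{Gl} and Boyd \cite{Boy1}. Boyd's value $C=1.3813\ldots$
is the best one for monic polynomials with complex coefficients. Borwein
\cite{Bor} considered segments. Pritsker \cite{Pr1} then found the best constant
for monic complex polynomials on any compact set of positive capacity; for
$[-2,2]$ it is $1.9081\ldots$. These results are sharp over the complex numbers,
but they use only one arithmetic fact, that the leading coefficient of $r$ is at
least $1$ in modulus. They leave open the best constant over the integers. They
also leave open whether exponential growth can occur at all when $p$ has small
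coefficients. The case of coefficients $0,\pm1$ is the subject of Boyd's paper
\cite{Boy2}, and Abbott \cite{Ab} reports extensive searches for large factors.

More is known for special factors. For {\it irreducible} $q$, Mignotte \cite{Mi2}
proved that $\log\|q\|=O(\sqrt n\,(h+\log n))$. Amoroso and Mignotte \cite{AM}
treated irreducible polynomials in $N$ variables, where $\sqrt n$ becomes
$n^{N/(N+1)}$, and Dubickas \cite{Du} showed that their bound is sharp up to a
logarithmic factor. Such estimates do not simply add up over the irreducible
factors of $q$, because their error terms are paid again for every repetition of a
factor. Nahshon and Shpilka \cite{NS} obtained a strong bound when the cofactor
$r$ is sparse. For general factors, the bounds in current use remain those of the
form (\ref{1.2}).

We determine $B(n,h)$ up to an additive error $O(\log n)$ when $h\ge n/5$, and up
to a factor $O(\log^{0.086}(1+n/h))$ when $16\log n\le h\le n$. In particular,
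the exponential loss in (\ref{1.2}) occurs only for polynomials with
exponentially large coefficients.

\section{Results}

Throughout the paper,
$$ L:=\log(1+n/h). $$
The letters $c,C$ denote positive constants. These constants, and those implied by
$\ll$ and $O$, depend at most on the number of variables.

\begin{thm}\label{thm1}
Let $0<h\le n$. If $p\in\Z[z]$ has degree at most $n$ and $\log\|p\|\le h$, then
every factor $q$ of $p$ satisfies
\begin{equation}\label{2.1}
\log\|q\|\le h+5\sqrt{nh}\;L.
\end{equation}
Conversely, if $n\ge2$ and $16\log n\le h\le n$, then
\begin{equation}\label{2.2}
B(n,h)\ge c\,\sqrt{nh}\;L^{\sqrt2-1/2}.
\end{equation}
\end{thm}

Here $\sqrt2-1/2=0.914\ldots$. We have not been able to close the remaining gap
between the two powers of $L$. The proof of (\ref{2.1}) uses the familiar relation
between the discriminant and the logarithmic energy of zeros (cf. \cite{Bi},
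\cite{FR} and \cite{Pr2}). The additional ingredient is Lemma \ref{lem1}, which
bounds the sum of the squares of all multiplicities at once. The factors in
(\ref{2.2}) are products of cyclotomic polynomials.

\begin{cor}\label{cor1}
Let $b_n$ be the largest value of $\log\|q\|$ over all factors of polynomials of
degree at most $n$ with coefficients $0,\pm1$. For large $n$,
$$ c\,\sqrt n\;\frac{(\log n)^{\sqrt2-1/2}}{\sqrt{\log\log n}}\le b_n\le
C\sqrt n\,(\log n)^{3/2}. $$
\end{cor}

We next turn to large $h$. Let $B^*(n,h)$ be the maximum in (\ref{1.1}) taken over
irreducible $q$ only.

\begin{thm}\label{thm2}
Let
$$ \gamma:=\frac{1+\sqrt{17}}{4}=1.2807\ldots,\qquad
\gamma^2=\frac{9+\sqrt{17}}{8}=1.6403\ldots. $$
If $q$ is a factor of $p\in\Z[z]$ and $\deg p\le n$, then
\begin{equation}\label{2.3}
\|q\|\le\gamma^n\,\|p\|\qquad\text{and}\qquad
\|q\|_{[-2,2]}\le\gamma^{2n}\,\|p\|_{[-2,2]}.
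\end{equation}
Neither constant can be decreased. More precisely, both $B(n,h)$ and $B^*(n,h)$
are equal to
\begin{equation}\label{2.4}
h+n\log\gamma+O(\log n)
\end{equation}
as $n\to\infty$, uniformly for $h\ge n/5$.
\end{thm}

Thus $\gamma$ and $\gamma^2$ take the place of $1.3813\ldots$ and $1.9081\ldots$
for integer polynomials.

Define $B_N(n,h)$ and $B_N^*(n,h)$ in the same way for polynomials in $N$
variables, of degree at most $n$ in each variable, using the sup norm on $\T^N$.

\begin{thm}\label{thm3}
Let $n\ge2$ and $C\log n\le h\le n$, where $C$ is sufficiently large. If $N\ge2$,
then
\begin{equation}\label{2.5}
(n^Nh)^{1/(N+1)}\ll B_N^*(n,h)\ll(n^Nh)^{1/(N+1)}
\end{equation}
and
\begin{equation}\label{2.6}
B_N(n,h)\ll(n^NhL)^{1/(N+1)}.
\end{equation}
If $N=1$, then $\sqrt{nh}\ll B^*(n,h)\ll\sqrt{nhL}$.
\end{thm}

The upper bounds for irreducible factors are versions of the results in
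\cite{Mi2} and \cite{AM}. What Theorem \ref{thm3} adds is the bound (\ref{2.6}) for
all factors, and a lower bound that matches in (\ref{2.5}) with no logarithmic
loss. Comparing its last assertion with (\ref{2.2}), we see that
$B(n,h)/B^*(n,h)\to\infty$ as $n/h\to\infty$ in this range. Hence the extremal
factors in (\ref{1.1}) are then reducible.

Finally, we give an application to symbolic computation. The notation
$\widetilde O$ suppresses powers of $\log(nb)$.

\begin{cor}\label{cor2}
Let $p_1,p_2\in\Z[z]$ be nonzero, of degree at most $n$, with coefficients of at
most $b$ bits. One can decide whether $p_2$ is a factor of $p_1$, and if so find
the quotient, in
\begin{equation}\label{2.7}
\widetilde O\big(n^{3/2}b^{1/2}+nb\big)
\end{equation}
bit operations. A Las Vegas algorithm finds $\gcd(p_1,p_2)$ and both cofactors in
expected time {\rm(\ref{2.7})}. For $b\ge C\log n$, the coefficients of the output
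may occupy $c\,(n^{3/2}b^{1/2}+nb)$ bits in both problems.
\end{cor}

The standard bound, which comes from (\ref{1.2}), is $\widetilde O(n^2+nb)$ (see
\cite[Corollary 11.14]{GG}).

\section{Proofs}

Let $M(f):=\exp\int_{\T^N}\log|f|$ be the Mahler measure, where integrals over
tori are normalized. It is multiplicative, $M(f)\le\|f\|$, and $M(f)\ge1$ for
every nonzero integer polynomial. We often use the inequality
\begin{equation}\label{3.1}
|1-\rho\zeta|\ge\sqrt\rho\,|1-\zeta|,\qquad |\zeta|\le1,\quad 0<\rho<1.
\end{equation}
It holds because the difference of the squares is $(1-\rho)(1-\rho|\zeta|^2)$.

The first lemma extends the classical bound for a single multiplicity (cf.
\cite{ET}). The radial projection in its proof goes back to Schur.

\begin{lem}\label{lem1}
Let $f(z)=a_0+\dots+a_dz^d$ be a complex polynomial with $a_0a_d\ne0$, whose
distinct zeros have multiplicities $\nu_1,\nu_2,\dots$. Then
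$$ \sum_i\nu_i^2\le\pi e\,d\,\eta,\qquad\text{where}\quad
\eta:=\log\frac{\|f\|}{\sqrt{|a_0a_d|}}. $$
\end{lem}

\begin{proof}
We may assume that $d\ge1$. Let $\theta_1,\dots,\theta_d$ be the arguments of the
zeros, listed with multiplicity, and set
$$ T(t):=\prod_{j=1}^d2\sin\frac{t-\theta_j}{2}. $$
Since $|z-\rho e^{i\theta}|^2\ge\rho|z-e^{i\theta}|^2$ for $z\in\T$ and $\rho>0$,
we have $|T|\le e^\eta$. Bernstein's inequality gives
$|T^{(k)}|\le(d/2)^ke^\eta$. Also, $\int_0^{2\pi}\log|T|\,dt=0$.

Put $\kappa:=2/(ed)$. Cover the argument of the $i$-th distinct zero by a closed
arc of length $\kappa\nu_i$. Whenever two arcs meet, replace them by one arc that
contains both and whose length is the sum of their lengths. The total length
remains $2/e$. We end with disjoint arcs $I$ of lengths $\kappa k_I$, where $I$
contains at least $k_I$ of the $\theta_j$ and $\sum k_I^2\ge\sum\nu_i^2$.

Regard $I$ as a real interval, write $k=k_I$, and take zeros $t_1,\dots,t_k\in I$
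of $T$. Since $T$ is real, the remainder formula for Hermite interpolation gives
$$ |T(t)|\le e^\eta\,\frac{(d/2)^k}{k!}\prod_{j=1}^k|t-t_j|,\qquad t\in I. $$
The mean of $\log|t-t_j|$ over $I$ is at most $\log(\kappa k)-1$, and
$k!\ge(k/e)^k$. Hence the mean of $\eta-\log|T|$ over $I$ is at least
$k\log(2/(\kappa d))=k$. This function is nonnegative and has integral $2\pi\eta$
over a period. Therefore $\kappa\sum k_I^2\le2\pi\eta$.
\end{proof}

For nonzero $q\in\Z[z_1,\dots,z_N]$, put
$$ S_j(q):=\sum_i\nu_i^2\deg_{z_j}f_i,\qquad S(q):=\max_jS_j(q). $$
Here $f_i$ runs over the distinct irreducible factors of $q$, up to sign, that
involve $z_j$ and differ from $\pm z_j$, and $\nu_i$ is the multiplicity of $f_i$.
If $p$ has degree at most $n$ in each variable and $\log\|p\|\le h$, then
\begin{equation}\label{3.2}
S(q)\le S(p)\le\pi e\,nh\qquad\text{for every factor $q$ of $p$}.
\end{equation}
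Indeed, let $w$ denote the variables other than $z_j$. For almost every
$w\in\T^{N-1}$, the sum of the squared multiplicities of the nonzero roots of
$p(\cdot,w)$ is $S_j(p)$. Remove the power of $z_j$, apply Lemma \ref{lem1}, and
integrate over $w$. The extreme coefficients are nonzero integer polynomials in
$w$, so their Mahler measures are at least $1$. This gives (\ref{3.2}).

\begin{lem}\label{lem2}
Let $q\in\Z[z_1,\dots,z_N]$ be nonzero, of degree at most $n$ in each variable.
Suppose that $\log M(q)\le h$, where $0<h\le n$, and put
$A:=\frac52nh+S(q)L$. Then
$$ \log\|q\|\le\tfrac32h+\sqrt{AL}\quad(N=1),\qquad
\log\|q\|\ll(n^{N-1}A)^{1/(N+1)}\quad(N\ge2). $$
\end{lem}

\begin{proof}
Let $u:=\log|q|$ on $\T^N$ and $\rho:=e^{-h/n}$, so that $-\log(1-\rho)\le L$. We
first show that
\begin{equation}\label{3.3}
\sum_{k\in\Z^N}|k_j|\,\rho^{|k_j|}\,|\hat u(k)|^2\le\frac A2,\qquad j=1,\dots,N.
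\end{equation}
Write $z=z_j$, keep the notation $w,f_i,\nu_i$ from above, and put
$D:=\sum\nu_i\deg_zf_i\le n$. Taking discriminants and resultants with respect to
$z$, we form the nonzero integer polynomial
$$ \Delta(w):=\prod_i{\rm Disc}(f_i)^{\nu_i^2}\prod_{i\ne i'}
{\rm Res}(f_i,f_{i'})^{\nu_i\nu_{i'}}. $$
Fix $w$ outside a null set, and let $\alpha,\beta$ run over the distinct nonzero
roots of $q(\cdot,w)$, with multiplicities $\nu_\alpha,\nu_\beta$. Set
$\alpha^*:=\alpha$ if $|\alpha|\le1$, and $\alpha^*:=1/\ov\alpha$ otherwise. Then
\begin{equation}\label{3.4}
\log|z-\alpha|=\log^+|\alpha|+\log|1-\alpha^*\ov z|,\qquad z\in\T.
\end{equation}
For $k\ne0$, the $k$-th Fourier coefficient of $u_w:=u(\cdot,w)$ therefore has
modulus $|\sum\nu_\alpha(\alpha^*)^{|k|}|/(2|k|)$, and
$$ 2\sum_{k\in\Z}|k|\rho^{|k|}|\hat u_w(k)|^2
=-\sum_{\alpha,\beta}\nu_\alpha\nu_\beta\log|1-\rho\,\alpha^*\ov{\beta^*}|. $$
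The terms with $\alpha=\beta$ contribute at most $S(q)L$. For the other terms,
(\ref{3.1}) and the inequality $|1-a\ov b|\ge|a-b|$ in the closed unit disk give
$$ |1-\rho\,\alpha^*\ov{\beta^*}|\ge\sqrt\rho\;
\frac{|\alpha-\beta|}{\max(1,|\alpha|)\max(1,|\beta|)}. $$
By the product formulas for discriminants and resultants, these terms contribute
at most
$$ \frac{nh}{2}+2\sum_i\nu_i(D-\nu_i)\log M(f_i(\cdot,w))-\log|\Delta(w)|. $$
The integral of this expression over $w$ is at most $\frac52nh$, because
$M(\Delta)\ge1$, $M(f_i)\ge1$ and $\sum\nu_i\log M(f_i)\le h$. Parseval's
identity now gives (\ref{3.3}).

Let $\ell>0$. By (\ref{3.1}) and (\ref{3.4}), the logarithm of the modulus of a
polynomial of degree at most $n$ exceeds its convolution with the Poisson kernel
of radius $e^{-\ell}$ by at most $n\ell/2$ on $\T$. Applying this in each variable
in turn, we obtain
\begin{equation}\label{3.5}
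\log\|q\|\le h+\frac{Nn\ell}{2}+\sum_{k\ne0}e^{-\ell|k|_1}|\hat u(k)|.
\end{equation}
If $N=1$, take $\ell=h/n$. By the Cauchy--Schwarz inequality and (\ref{3.3}), the
last sum is at most $(A/2)^{1/2}(2L)^{1/2}$.

If $N\ge2$, take $\ell=(A/n^2)^{1/(N+1)}\ge h/n$. By (\ref{3.3}), we have
$\sum|k|_\infty\rho^{|k|_\infty}|\hat u(k)|^2\le NA/2$. Hence the square of the
last sum in (\ref{3.5}) is at most
$$ \frac{NA}{2}\sum_{k\ne0}\frac{e^{-\ell|k|_\infty}}{|k|_\infty}
\ll A\,\ell^{1-N}=(n\ell)^2. $$
Thus $\log\|q\|\ll n\ell$, as required.
\end{proof}

The next two lemmas concern the polynomial
$$ P_{\lambda,K}(z):=\prod_{d=1}^K(1-z^d)^\lambda,\qquad \lambda,K\ge1. $$
Up to sign, it equals $\prod_{m\le K}\Phi_m^{\nu_m}$, where $\Phi_m$ is the $m$-th
cyclotomic polynomial and $\nu_m:=\lambda\lfloor K/m\rfloor$. We find a small
multiple of it by the lattice method of Bombieri and Vaaler \cite{BV}.

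\begin{lem}\label{lem3}
If $2\lambda K^2\le n$, then $P_{\lambda,K}$ is a factor of a nonzero integer
polynomial of degree at most $n$ whose coefficients are bounded in modulus by
$$ \exp\left(\frac{\lambda^2K^2}{n}\,(1+\log K)
\Big(5+\log\frac{n}{\lambda K^2}\Big)\right). $$
\end{lem}

\begin{proof}
Write $P=P_{\lambda,K}$, $D:=\deg P\le n/2$ and $s:=n+1-D>n/2$. For a weight
$\omega$ on $\T$, let $\mathcal D_s(\omega)$ be the determinant of the Toeplitz
matrix $(\int_\T z^{j-k}\omega)_{0\le j,k<s}$. It increases with $\omega$.

The coefficient vectors of $P,zP,\dots,z^{s-1}P$ span a lattice in $\Z^{n+1}$ with
Gram determinant $\mathcal D_s(|P|^2)$. Every $s$-dimensional central section of
$[-1,1]^{n+1}$ has volume at least $2^s$, by Vaaler's theorem \cite{Va}. Hence
Minkowski's theorem gives a nonzero lattice vector with entries bounded by
$\mathcal D_s(|P|^2)^{1/(2s)}$.

Suppose that $\omega=\prod_j|1-a_jz|^2$ with $|a_j|<1$. The ratio
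$\mathcal D_{s+1}(\omega)/\mathcal D_s(\omega)$ is the minimum of
$\int|g|^2\omega$ over monic $g$ of degree $s$, so it is at least $1$ by Jensen's
inequality. By the strong Szeg\H o theorem \cite[Chapter 6]{Si},
\begin{equation}\label{3.6}
\mathcal D_s(\omega)\le\lim_{s\to\infty}\mathcal D_s(\omega)
=\prod_{i,j}|1-a_i\ov{a_j}|^{-1}.
\end{equation}
Let $\zeta,\xi$ run over the distinct zeros of $P$, and put
$\delta_\zeta:=\nu_\zeta/n\le1/2$. By (\ref{3.1}),
$|z-\zeta|^2\le e^{\delta_\zeta}|1-e^{-\delta_\zeta}\ov\zeta z|^2$ on $\T$. We now
apply (\ref{3.6}). For $\zeta\ne\xi$ we use (\ref{3.1}) again, and for $\zeta=\xi$
we use $1-e^{-2\delta_\zeta}\ge\delta_\zeta$. The result is
$$ \log\mathcal D_s(|P|^2)\le(s+D)\sum_\zeta\nu_\zeta\delta_\zeta
+\sum_\zeta\nu_\zeta^2\log\frac1{\delta_\zeta}-\sum_\zeta\nu_\zeta\log b_\zeta, $$
where $b_\zeta:=\prod_{\xi\ne\zeta}|\zeta-\xi|^{\nu_\xi}$.

Let $\zeta$ have order $m$, and put $k:=\lfloor K/m\rfloor$. Computing the first
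nonzero Taylor coefficient of $P$ at $\zeta$, we find that
$$ b_\zeta^{1/\lambda}=\prod_{d\le K,\ m\mid d}d\prod_{d\le K,\ m\nmid d}
|1-\zeta^d|=m^{2k}\,k!\prod_{km<d\le K}|1-\zeta^d|. $$
The last product is the modulus of a nonzero algebraic integer. Thus the mean of
$\log b_\zeta$ over the primitive $m$-th roots of unity is at least
$\nu_m\log(m^2k/e)$. Since $s+D\le2n$ and $km\ge K/2$, we conclude that
\begin{align*}
\log\mathcal D_s(|P|^2)&\le\sum_{m\le K}\varphi(m)\,\nu_m^2
\Big(3+\log\frac{n}{\lambda\lfloor K/m\rfloor^2m^2}\Big)\\
&\le\lambda^2K^2(1+\log K)\Big(5+\log\frac n{\lambda K^2}\Big).
\end{align*}
The lemma follows because $2s>n$.
\end{proof}

\begin{lem}\label{lem4}
For $K\ge2$, the polynomial $P_{\lambda,K}$ has a factor $q$ with
$\log\|q\|\gg\lambda K(\log K)^{\sqrt2}$.
\end{lem}

\begin{proof}
Put $F_m(\theta):=\log|\Phi_m(e^{i\theta})|$. This function has mean zero, so the
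mean of $\sum\nu_m\max(F_m,0)$ is $\frac12\sum\nu_m\|F_m\|_1$. Choose $\theta_0$
where that sum is at least its mean, and let $q$ be the product of those
$\Phi_m^{\nu_m}$ for which $F_m(\theta_0)>0$. Since $\nu_m\ge\lambda K/(2m)$, it
suffices to prove that
\begin{equation}\label{3.7}
{\sum_m}'\,\frac{\|F_m\|_1}{m}\gg(\log K)^{\sqrt2},
\end{equation}
where $\sum'$ runs over squarefree $m\le K$.

Let $\tau$ be the divisor function and $\mu$ the M\"obius function, and let
$\varpi$ denote a prime. For squarefree $m$, we have
$F_m=-\sum_{j\ge1}c_m(j)\cos(j\theta)/j$, where the Ramanujan sum is
$c_m(j)=\mu(m/g)\varphi(g)$ with $g=\gcd(m,j)$. Therefore
$$ \|F_m\|_2^2\le\frac{\pi^2}{12}\sum_{g\mid m}\frac{\varphi(g)^2}{g^2}\le\tau(m). $$
For $G_m(\theta):=-\sum_{d\mid m}\mu(m/d)\cos d\theta$, we have
$$ \int F_mG_m=\frac12\prod_{\varpi\mid m}\Big(2-\frac1\varpi\Big)
\qquad\text{and}\qquad\|G_m\|_4^4\le Y(m), $$
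where $Y(m)$ counts the solutions of $d_1+d_2=d_3+d_4$ in divisors of $m$.
H\"older's inequality gives
$\int F_mG_m\le\|F_m\|_1^{1/2}\|F_m\|_2^{1/2}\|G_m\|_4$. We divide by
$m\,\tau(m)^{1/2}$, sum over $m$, and use H\"older's inequality again:
$$ \frac12{\sum_m}'\,\frac1m\prod_{\varpi\mid m}\frac{2-1/\varpi}{\sqrt2}\le
\Big({\sum_m}'\frac{\|F_m\|_1}{m}\Big)^{\frac12}
\Big({\sum_m}'\frac{\tau(m)^{1/2}}{m}\Big)^{\frac14}
\Big({\sum_m}'\frac{Y(m)}{m\,\tau(m)^{3/2}}\Big)^{\frac14}. $$
If $f\ge0$ is multiplicative and $f(\varpi)=\sqrt2+O(1/\varpi)$, then $\sum'f(m)/m$
has the exact order $(\log K)^{\sqrt2}$ (see \cite[Theorem 1.1]{IK}). This applies
to the left side and to the middle sum on the right. Hence (\ref{3.7}) follows
once the last sum is shown to be $O((\log K)^{\sqrt2})$.

Call a solution trivial if $\{d_1,d_2\}=\{d_3,d_4\}$. There are at most
$2\tau(m)^2$ trivial solutions, and their contribution is of the required size.
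For squarefree $l$, let $W(l)$ count the nontrivial solutions with greatest common
divisor $1$ and least common multiple $l$. Then $m$ has at most
$\tau(m)\sum_{l\mid m}W(l)$ nontrivial solutions. Their total contribution is at
most $(1+\log K)\sum_lW(l)/l$, so it remains to show that this series converges.

Clearly $W(1)=0$. Write $l=\varpi l'$, where $\varpi$ is the largest prime factor
of $l$. In a solution counted by $W(l)$, the indices $i$ with $\varpi\mid d_i$
form a nonempty proper subset of $\{1,2,3,4\}$. The equation thus reads
$\varpi x+y=0$, where $x$ and $y$ are nonempty signed sums of the divisors
$\gcd(d_i,l')$. If $x=0$, then $y=0$; in this case each sum has two terms, and the
solution is trivial. Hence $x\ne0$, and $\varpi$ is determined by the subset and
the four divisors of $l'$. Grouping the numbers $l'>1$ by their largest prime
factor $\varpi'<\varpi$, we obtain
$$ \sum_l\frac{W(l)}{l}\le14+14\sum_{\varpi'}\frac{16}{\varpi'^2}
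\prod_{\varpi''<\varpi'}\Big(1+\frac{16}{\varpi''}\Big)
\ll\sum_{\varpi'}\frac{(\log\varpi')^{16}}{\varpi'^2}<\infty. \qedhere $$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We have $\log M(q)\le\log M(p)\le h$ and $L\ge\log2$. By (\ref{3.2}), the quantity
$A$ of Lemma \ref{lem2} satisfies
$$ A\le nh\Big(\frac52+\pi eL\Big)\le\frac{49}{4}\,nhL. $$
Since $h/2\le\sqrt{nh}\,L$, that lemma gives (\ref{2.1}).

If $n/h$ is bounded, then (\ref{2.2}) follows by taking $p=q=\lfloor e^h\rfloor$.
Suppose that $n/h$ is large, and put
$$ \lambda:=\Big\lfloor\frac{h}{8L}\Big\rfloor,\qquad
K:=\Big\lfloor\sqrt{\frac n{2\lambda}}\Big\rfloor. $$
Here $\lambda\ge1$, because $L\le2\log n$. Moreover, $2\le n/(\lambda K^2)\le8$
and $L/3\le\log K\le L-1$. Lemma \ref{lem3} gives a multiple $p$ of
$P_{\lambda,K}$ whose coefficients are bounded by $e^{4\lambda L}\le e^{h/2}$.
Hence $\|p\|\le(n+1)e^{h/2}\le e^h$. Since $\lambda K\gg\sqrt{nh/L}$, Lemma
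\ref{lem4} gives (\ref{2.2}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The upper bound is (\ref{2.1}) with $h=\log(n+1)$. For the lower bound, take
$\lambda=1$ and $K=\lfloor\frac12\sqrt{n/(\log n\log\log n)}\rfloor$. For large
$n$, the bound of Lemma \ref{lem3} is less than $2$, so the multiple found there
has coefficients $0,\pm1$. Now apply Lemma \ref{lem4}.
\end{proof}

We obtain irreducible factors by a standard rounding device.

\begin{lem}\label{lem5}
Let $g$ be a real polynomial in $N$ variables, of degree less than $d$ in each.
There is an irreducible $q\in\Z[z_1,\dots,z_N]$, of degree at most $d$ in each
variable, with $\|q-g\|\le3d^N$.
\end{lem}

\begin{proof}
Move each coefficient of $g/2$ by at most $1$ to obtain an integer polynomial
$g_1$ with odd constant term. Then $q:=z_1^d+2g_1$ is irreducible by Eisenstein's
criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
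We begin with the segment, which we translate to $E:=[0,4]$. Let $P=QR$ with
$Q,R\in\Z[y]$ and $\deg P\le n$. Choose $u\in E$ with $|Q(u)|=\|Q\|_E$. By the
symmetry $y\mapsto4-y$, we may assume that $u\le2$.

Replace each factor $y-\alpha$ of $Q$ with nonreal $\alpha$ by the real polynomial
$$ {\rm Re}\big((y-\alpha)\,\ov{(u-\alpha)}\big)/|u-\alpha|,\qquad y\in\mathbb R. $$
This preserves $|Q(u)|$ and increases neither $\|P\|_E$ nor $\deg P$. Thus we may
assume that $Q$ has only real zeros. We shall not use the integrality of $Q$.

For a function $V$ on the plane and a polynomial $F(y)=b\prod(y-y_j)$, put
$V[F]:=\log|b|+\sum V(y_j)$. We construct $V$ with three properties:
\begin{enumerate}
\item[(a)] $V[R]\ge0$;
\item[(b)] $V[P]\le\log\|P\|_E+2n\log\gamma$;
\item[(c)] $V(y)\ge\log|y-u|$ for all real $y$.
\end{enumerate}
They imply that $\log|Q(u)|\le V[Q]=V[P]-V[R]\le\log\|P\|_E+2n\log\gamma$, which
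is the second inequality in (\ref{2.3}). Note that (a) and (b) are preserved under
convex combinations.

For a segment $J$ of length $4$, let $\mu_J$ be its equilibrium measure. Since $J$
has capacity $1$, its Green function with pole at infinity is
$g_J(x)=\int\log|x-t|\,d\mu_J(t)\ge0$ (see \cite{Ra}).

Our first function is the one used in \cite{Boy1} and \cite{Pr1}, namely
$$ V_v(y):=\log^+|y-v|,\qquad 1\le v\le2. $$
Property (a) is clear. The number $V_v[P]$ is the mean of $\log|P|$ on the circle
$|y-v|=1$. The Bernstein--Walsh inequality $|P|\le\|P\|_E\,e^{ng_E}$ and Fubini's
theorem give
$$ V_v[P]\le\log\|P\|_E+n\int\log^+|y-v|\,d\mu_E(y). $$
By Jensen's inequality, the integral is at most $\log(1+I(v))$, where
$$ I(v):=\int\max(|y-v|-1,0)\,d\mu_E(y). $$
The function $I$ is convex and symmetric about $v=2$, so $I(v)\le I(1)=2/\pi$. Now
(b) follows from $1+2/\pi=1.6366\ldots<\gamma^2$. If $1\le u\le2$, we take $V=V_u$.

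Our second function uses the integrality of the lowest nonzero coefficient of
$R$. Let $J:=[1/4,17/4]$ and
$$ U(y):=\int\log|1-yt|\,d\mu_J(t). $$
Then $U[F]=\int\log|t^{\deg F}F(1/t)|\,d\mu_J(t)$. The reversed polynomial of $R$
is a nonzero integer polynomial and $g_J\ge0$, so (a) holds. Property (b) holds
because $1/t\in E$ for $t\in J$, and
$$ \int\log t\,d\mu_J(t)=g_J(0)=\log\frac{9+\sqrt{17}}{8}=2\log\gamma. $$

If $0\le u<1$, write $u=2-2^\theta$ with $0<\theta\le1$, and take
$V:=\theta U+(1-\theta)V_1$. With $G:=e^U$, property (c) becomes
\begin{equation}\label{3.8}
|y-u|\le G(y)^\theta\max(1,|y-1|)^{1-\theta},\qquad y\in\mathbb R.
\end{equation}
Put $a:=4/17$. We have $G(0)=1$, and $G(y)=|y|\,e^{g_J(1/y)}\ge|y|$ for $y\ne0$.
Also, $G$ is concave on $(-\infty,a]$, being a geometric mean of nonnegative
linear functions. We check (\ref{3.8}) on three intervals.

For $y\le0$, the function $G(y)-|y|$ is concave and nonnegative on a half-line.
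Hence it is at least its value $1$ at $y=0$. The right side of (\ref{3.8}) is
therefore at least $1+|y|\ge|y-u|$.

For $y\ge2$, it suffices to show that $y-u\le y^\theta(y-1)^{1-\theta}$. Equality
holds at $y=2$. The derivative of the right side is
$$ \theta\Big(\frac{y-1}{y}\Big)^{1-\theta}+(1-\theta)
\Big(\frac y{y-1}\Big)^\theta, $$
which is at least $1$ by the arithmetic-geometric mean inequality.

For $0\le y\le2$, we have $y-u\le y^\theta$ by concavity, since this holds at both
endpoints. It remains to show that $u-y\le G(y)^\theta$. Observe that
$$ 2^\theta+a^\theta\ge\frac{16}{17}\big(2^\theta+4^{-\theta}\big)
\ge\frac{16}{17}\cdot\frac{3}{4^{1/3}}>\frac{30}{17}=2-a. $$
Thus $u-a\le a^\theta$, which gives the claim for $y\ge a$. The claim also holds
at $y=0$, and hence on $[0,a]$ by the concavity of $G^\theta$. This proves
(\ref{3.8}), and with it the inequality for the segment.

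If $f\in\Z[z]$, then $f(z)f(1/z)$ is an integer polynomial in $y=z+1/z$ of degree
at most $\deg f$, and its norm on $[-2,2]$ is $\|f\|^2$. Hence the second
inequality in (\ref{2.3}) implies the first. In the same way, a smaller constant
for the segment would give a smaller constant for the circle. It remains to prove
the lower bound in (\ref{2.4}) for $B^*(n,h)$.

Let $k:=\lfloor n/\sqrt{17}\rfloor$, and let $t(x)$ be the monic polynomial of
degree $k$ that is orthogonal to all polynomials of lower degree on
$\{0,1,\dots,n-1\}$. This is a discrete Chebyshev polynomial, and
\cite[\S2.8]{Sz}
$$ \sigma:=\sum_{j=0}^{n-1}t(j)^2=\frac{k!^4}{(2k)!}\binom{n+k}{2k+1}. $$
By orthogonality, $F(z):=\sum_{j<n}t(j)z^j=(z-1)^kg(z)$, where $g$ is a real
polynomial and $g(1)=\sum t(j)\binom jk=\sigma/k!$. Since $\|F\|^2\le n\sigma$,
Stirling's formula gives
$$ \frac{g(1)^2}{\|F\|^2}\ge\frac1n\binom{n+k}{2k+1}\binom{2k}{k}^{-1}
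=\Big(\frac{\sqrt{17}+1}{\sqrt{17}-1}\Big)^ne^{O(\log n)}
=\gamma^{2n}e^{O(\log n)}. $$
Rescale $F$ and $g$ so that $\|F\|=e^h/2$. Lemma \ref{lem5} gives an irreducible
$q$ with $\deg q\le n-k$ and $\|q-g\|\le3n$. Then $p:=(z-1)^kq$ satisfies
$$ \|p\|\le e^h/2+3n\,2^k\le e^h $$
for large $n$, because $(\log2)/\sqrt{17}<1/5$. Finally,
$\log|q(1)|\ge h+n\log\gamma-O(\log n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For any factor $q$, the quantity $A$ of Lemma \ref{lem2} is $O(nhL)$ by
(\ref{3.2}). If $q$ is irreducible, then $S(q)\le n$, and so $A\ll nh$ because
$L\le h$. All the upper bounds now follow from Lemma \ref{lem2}.

We prove the lower bound for every $N\ge1$. If $n/h$ is bounded, take
$p=q=z_1+\lfloor e^h\rfloor-1$. Otherwise, put
$$ t:=\varepsilon\,(n^Nh)^{1/(N+1)},\qquad \ell:=t/n,\qquad
\Omega:=\{e^{i\theta}\in\T^N:\ |\theta_j|\le\ell\text{ for all }j\}. $$
The small constant $\varepsilon=\varepsilon(N)$ is fixed below. We may assume that
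$n/h$, and hence $t/h$, is large in terms of $\varepsilon$.

We first find an integer polynomial that is very small on $\Omega$. Let
$$ d:=\lfloor n/2\rfloor,\qquad H:=\lfloor e^{h/2}\rfloor,\qquad X:=Hd^N,\qquad
K:=\lceil e^2Nt\rceil. $$
Consider the polynomials $\sum c_az^a$ with $a\in\{0,\dots,d-1\}^N$ and
$c_a\in\{0,\dots,H\}$. There are at least $\exp(d^Nh/2)$ of them. Their moments
$m_\beta:=\sum c_a(a/n)^\beta$, where $\beta$ is a multi-index, lie in $[0,X]$.
Cut $[0,X]$ into $\lceil e^{2K}\rceil$ equal parts. The vectors
$(m_\beta)_{|\beta|\le K}$ then fall into at most
$$ \lceil e^{2K}\rceil^{(K+1)^N}=\exp\big(O(\varepsilon^{N+1}n^Nh)\big) $$
cells. If $\varepsilon$ is small, two polynomials share a cell. Their difference
$r\ne0$ has $\|r\|\le X$. Its moments satisfy $|m_\beta|\le X$ for all $\beta$, and
$|m_\beta|\le Xe^{-2K}$ for $|\beta|\le K$. Since
$r(e^{i\theta})=\sum_\beta m_\beta(in\theta)^\beta/\beta!$, we obtain
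\begin{equation}\label{3.9}
\|r\|_\Omega\le Xe^{Nt-2K}+X\sum_{j>K}\frac{(Nt)^j}{j!}\le2Xe^{-t}.
\end{equation}

Next, let $s:=\lfloor n/8\rfloor$, and let $T_s$ be the Chebyshev polynomial with
$T_s(\cos x)=\cos sx$. The formula
$$ g(e^{i\theta}):=e^{is(\theta_1+\dots+\theta_N)}\,
T_s\Big(\frac{1-\cos\ell+\cos\theta_1+\dots+\cos\theta_N}{N}\Big) $$
defines a real polynomial of degree at most $2s$ in each variable. Outside
$\Omega$, the argument of $T_s$ lies in $[-1,1]$, so that $|g|\le1$. The largest
value of the argument is attained at $\theta=0$, and lies between
$\cosh(\ell/\sqrt{3N})$ and $\cosh\ell$. Hence
$$ \tfrac12e^{ct}\le g(1,\dots,1)=\|g\|\le e^t, $$
and $\|gr\|\le2X$ by (\ref{3.9}). Lemma \ref{lem5} gives an irreducible $q$, of
degree at most $2s+1$ in each variable, with $\|q-g\|\le3n^N$. Then $p:=qr$ has
degree at most $n$ in each variable, and
$$ \|p\|\le2X+3n^NX\le5n^{2N}e^{h/2}\le e^h. $$
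Since $t/h$ is large and $h\ge\log n$, we have $\log|q(1,\dots,1)|\gg t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We run the usual algorithms \cite[Chapters 6 and 8--11]{GG} with a smaller
precision. By Theorems \ref{thm1} and \ref{thm2}, every factor of $p_1$ or $p_2$
has norm less than $2^\Lambda$, where $\Lambda=\widetilde O(\sqrt{nb}+b)$ is an
explicit integer. It suffices to achieve the cost $\widetilde O(n\Lambda)$.

For exact division, divide the integer $p_1(2^{\Lambda+2})$ by
$p_2(2^{\Lambda+2})$. If $p_2$ is a factor of $p_1$, then the signed digits of the
result in base $2^{\Lambda+2}$ are the coefficients of the quotient. One
multiplication checks the candidate.

For the greatest common divisor $q$, first remove the contents. Let $a$ be the
leading coefficient of $p_1$. Modulo a prime that does not divide $a$, the gcd has
degree at least $\deg q$. It equals $q$ up to a unit unless the prime divides
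${\rm Res}(p_1/q,p_2/q)$. By Hadamard's inequality, only $O(n\Lambda)$ primes
divide $a$ or this resultant.

Choose $C\Lambda$ distinct primes at random among the first $Cn\Lambda$, discard
those that divide $a$, and compute the monic modular gcds. Keep those of least
degree, multiply them by $a$, and combine them by Chinese remaindering. With
probability at least $1/2$, the primitive part of the result is $\pm q$. Test it by
exact division, which also gives the cofactors, and repeat if the test fails. A
candidate that passes divides $q$ and has degree at least $\deg q$, so it is
correct. Each round costs $\widetilde O(n\Lambda)$ with fast arithmetic.

It remains to bound the output size from below. If $b\ge n$, take $p_2=1$.
Otherwise, apply the proof of Theorem \ref{thm3} with $N=1$, degree
$n':=\lfloor n/3\rfloor$ and $h=b/4$. It gives $p=qr$ with $\|p\|,\|r\|\le e^h$ and
$\log|q(1)|\gg\sqrt{nb}$. Put $p_1:=(1+z+\dots+z^{2n'})\,p$ and $p_2:=r$. These
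polynomials have coefficients of at most $b$ bits, while at least $n'$
coefficients of $p_1/p_2$ are equal to $q(1)$.
\end{proof}

\end{document}
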